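\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\two}{\mathrm{II}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Jac}{Jac}

\title[The critical exponent for flat isometric immersions]
{The critical exponent for fractional Sobolev\\ isometric immersions of planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
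\subjclass[2020]{35D30, 46E35, 53C24, 53A05}
\keywords{Fractional Sobolev spaces, isometric immersions, developability, Nash--Kuiper theorem}

\begin{document}

\begin{abstract}
We prove that the $W^{1+s,2/s}$ isometric immersions of a flat domain into $\R^3$ are all developable if and only if $s\ge 2/3$. Sufficiency is a theorem of Li, Pakzad and Schikorra, which we extend to the borderline Besov class that they conjectured. Below the threshold we prove a Nash--Kuiper theorem: every strictly short immersion is a uniform limit of $C^1$ isometric immersions that lie in $W^{1+s,2/s}$ for all $s<2/3$. Flexibility was previously known for $s<1/3$. The construction replaces corrugations by a repeated subdivision of the vertices of a crease pattern.
\end{abstract}

\maketitle

\section{Introduction}

This article locates the transition from flexibility to rigidity for isometric immersions of planar domains into $\R^3$ in the scale invariant spaces $W^{1+s,2/s}$. We enlarge the class of immersions shown to be developable in \cite{LPS}, and we prove that the restriction $s\ge 2/3$ made there cannot be relaxed.

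\subsection{Background}
A $C^2$ isometric immersion of a flat domain is developable \cite{HN}, while $C^1$ isometric immersions approximate every strictly short immersion \cite{Nash,Kuiper}. Developability was extended to $W^{2,2}$ by Pakzad \cite{P}, to the little H\"older class $c^{1,2/3}$ by De Lellis and Pakzad \cite{DLP}, and to $W^{1+s,2/s}$ with $s\ge2/3$ by Li, Pakzad and Schikorra \cite{LPS}. The same exponent appears for positively curved surfaces, in the theorem of Borisov (see \cite{CDS}) and in its recent extension to $C^1\cap W^{5/3,3}$ by Newell and Nguyen \cite{NN}.

On the flexible side, the best result for surfaces in $\R^3$ is that of Cao, Hirsch and Inauen \cite{CHI}, who reach $C^{1,\alpha}$ for $\alpha<1/3$; see also \cite{In,IL}. This gives flexibility in $W^{1+s,2/s}$ for $s<1/3$.

The range $1/3\le s<2/3$ has remained open, and there were reasons to expect rigidity for $s>1/2$. In that range the second fundamental form and the Jacobian of the Gauss map are well-defined distributions \cite{BN,LPS}, and Cartan's structural equations hold for continuous frames \cite{NN}. Moreover, $1/2$ is the threshold conjectured by Gromov in the H\"older scale \cite{Gr}.

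\subsection{Main Results}
As in \cite{DLP}, we call $u\in C^1(\Omega,\R^3)$ \emph{developable} if each $x\in\Omega$ either has a neighborhood on which $u$ is affine, or lies on a line $L$ such that $\nabla u$ is constant on the component of $x$ in $L\cap\Omega$.

\begin{theorem}\label{rigid}
Let $\Omega\subset\R^2$ be open and $2/3\le s<1$. Let $u:\Omega\to\R^3$ be locally Lipschitz with $(\nabla u)^T\nabla u=I$ a.e. Assume that for every compact $K\subset\Omega$
\begin{equation}\label{besov}
\int_K|\nabla u(x+h)-\nabla u(x)|^{2/s}\,dx=o(|h|^2)\qquad\text{as }h\to0 .
\end{equation}
Then $u$ is locally of class $c^{1,s/2}$ and is developable.
\end{theorem}

Condition \eqref{besov} says that $\nabla u$ lies locally in the little Besov space $b^s_{2/s,\infty}$, which is strictly larger than $W^{s,2/s}$. Thus Theorem \ref{rigid} contains \cite[Theorem 1]{LPS}, and for $s=2/3$ it proves the extension of that theorem conjectured in \cite[Remark 2.2]{LPS}. It also covers $c^{1,2/3}$ and $W^{5/3,q}$ for $q>3$.

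Our main result is the converse. An immersion $u_0$ is \emph{strictly short} if $(\nabla u_0)^T\nabla u_0<I$.

\begin{theorem}\label{flex}
Let $\Omega\subset\R^2$ be open and bounded, and let $u_0$ be a smooth strictly short immersion of a neighborhood of $\overline\Omega$ into $\R^3$. For every $\e>0$ there is an isometric immersion
\[
u\in C^1(\overline\Omega,\R^3)\cap\bigcap_{0<s<2/3}W^{1+s,\frac2s}(\Omega,\R^3)
\qquad\text{with}\qquad \|u-u_0\|_{C^0(\overline\Omega)}<\e .
\]
\end{theorem}

If $\Omega$ contains a disk of radius $d$, the image of a developable isometric immersion contains a segment of length $d/2$. Taking $u_0(x)=(\lambda x,0)$ with $\lambda$ small, we obtain the following.

\begin{corollary}
Let $\Omega\subset\R^2$ be nonempty, open and bounded, and let $0<s<1$. All isometric immersions in $W^{1+s,2/s}(\Omega,\R^3)$ are developable if and only if $s\ge2/3$. For $s<2/3$ there are such immersions into arbitrarily small balls.
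\end{corollary}

The exponent in \cite[Theorem 2]{LPS}, on curl-free maps with vanishing distributional Jacobian, is optimal as well.

\begin{theorem}\label{MA}
Let $\Omega\subset\R^2$ be open and bounded, and let $\e>0$. There is a continuous map $f\in\bigcap_{1/2<s<2/3}W^{s,2/s}(\Omega,\R^2)$ with $\curl f=0$ and $\Jac(f)=0$ in the sense of distributions, which is not constant on any segment of length $\e$.
\end{theorem}

\begin{remark}
In \eqref{besov} one cannot replace $o$ by $O$. The cone of \cite[Remark 1.4]{LPS} satisfies the weaker bound and is not $C^1$.
\end{remark}

\begin{remark}
We do not decide the H\"older problem, which stays open for $1/3\le\alpha\le2/3$. Our maps concentrate at very small scales, and we prove no H\"older estimate for their gradients. Theorem \ref{flex} does show that a proof of rigidity in $C^{1,\alpha}$ with $\alpha<2/3$ must use more than the scale invariant Sobolev norms of $\nabla u$.
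\end{remark}

The idea behind Theorem \ref{flex} is as follows. Put $p=2/s>3$. A perturbation of $\nabla u$ of amplitude $\rho$ on a disk contributes about $\rho^p$ to the $p$-th power of the $W^{s,p}$ seminorm, whatever the radius of the disk. We therefore measure a short map by the sum of the $\rho^p$ over the disks on which it has still to be corrected. For a piecewise affine isometry, the creases can be rounded at a negligible cost. The main point is that a vertex with four creases can be traded for $k^3$ vertices with fold angles $O(1/k)$. Their total cost $k^{3-p}$ tends to zero exactly when $p>3$.

Several ingredients are borrowed. The proof of Theorem \ref{rigid} combines the commutator estimate of \cite{CET,CDS} with the skew perturbation of Kirchheim \cite{Ki}, used as in \cite{LP,LPS}. Our piecewise affine approximation is a version of the construction of Burago and Zalgaller \cite{BZ}, and our rounded creases are modeled on the ridges of Conti and Maggi \cite{CM}. The count $k^3$ is inspired by the H\"older maps into the Heisenberg group of Wenger and Young \cite{WY}, where the cubic Dehn function produces the exponent $2/3$. There, no condition forces the map to be a gradient. For another transfer of constructions from the von K\'arm\'an system to isometric immersions, see \cite{IL}.

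The paper is organized as follows. Section \ref{prelim} collects the estimates needed for Theorem \ref{rigid}, which is proved in Section \ref{secrigid}. Section \ref{seccells} defines the cost and treats creases. Section \ref{seccones} shows that vertices have zero cost. Section \ref{secstage} contains one stage of the iteration, and Section \ref{secfinal} proves Theorems \ref{flex} and \ref{MA}.

\section{Preliminaries}\label{prelim}

\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$, $B_r$ for the disk of radius $r$ about the origin, and $2B$ for the disk concentric with $B$ with twice its radius. We put $x^\perp=(-x_2,x_1)$ and
\[
[f]^p_{W^{s,p}(\Omega)}=\int_\Omega\int_\Omega\frac{|f(x)-f(y)|^p}{|x-y|^{2+sp}}\,dx\,dy .
\]
In this section and the next, $u$ is as in Theorem \ref{rigid}, $p=2/s\in(2,3]$ and $F=\nabla u$. All estimates are local in $\Omega$.

\subsection{Mollification and commutator estimates}
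Let $u_\e=u*\varphi_\e$ be a standard mollification, $F_\e=\nabla u_\e$ and $g_\e=F_\e^TF_\e$.

\begin{lemma}\label{moll}
On every compact $K\subset\Omega$ we have $g_\e\to I$ uniformly and $\int_K|\nabla g_\e|(1+|\nabla F_\e|)\to0$.
\end{lemma}

\begin{proof}
Let $\mu_\e(x)=\fint_{B(x,\e)}\fint_{B(x,\e)}|F(a)-F(b)|^p\,da\,db$. By \eqref{besov}, $\int_K\mu_\e=o(\e^2)$. Since $\mu_\e(x)\lesssim\fint_{B(x,\e)}\mu_{2\e}$, we also have $\mu_\e\to0$ uniformly on $K$. Clearly $\e|\nabla F_\e|\lesssim\mu_\e^{1/p}$, and the identity
\[
I-g_\e(x)=\frac12\iint (F(a)-F(b))^T(F(a)-F(b))\,\varphi_\e(x-a)\varphi_\e(x-b)\,da\,db
\]
gives $|I-g_\e|+\e|\nabla g_\e|\lesssim\mu_\e^{2/p}$. As $2<p\le3$, both $\e^{-2}\int_K\mu_\e^{3/p}$ and $\e^{-1}\int_K\mu_\e^{2/p}$ tend to zero.
\end{proof}

Hence $u_\e$ is an immersion for small $\e$. Let $n_\e$ be its unit normal and $\two_\e$ its second fundamental form. The tangential part of $\nabla^2u_\e$ is $O(|\nabla g_\e|)$, and $|\nabla g_\e|\lesssim|\nabla F_\e|$. So for each component
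\begin{equation}\label{darboux}
\det\nabla^2u_\e^m=(n_\e^m)^2\det\two_\e+O(|\nabla g_\e||\nabla F_\e|).
\end{equation}
The sum over $m$ of the left hand sides is $-\frac12\curl\curl g_\e$. One integration by parts then gives, for smooth compactly supported $\psi$,
\begin{equation}\label{gauss}
\Big|\int\psi\det\two_\e\Big|\lesssim\int\big(|\nabla\psi|+|\psi||\nabla F_\e|\big)|\nabla g_\e| .
\end{equation}

\subsection{Restrictions to circles}
Fix $r\in(1/2,s)$, so that $rp>1$ and $F\in W^{r,p}_{loc}$. Put $E(x,R)=R^{rp-2}[F]^p_{W^{r,p}(B(x,3R))}$. If the points $x_i$ of a compact set are at mutual distance at least $R$, then \eqref{besov} gives
\begin{equation}\label{sumE}
\sum_iE(x_i,R)\lesssim R^{rp-2}\int_{|h|<6R}\frac{o(|h|^2)}{|h|^{2+rp}}\,dh=o(1)\qquad\text{as }R\to0,
\end{equation}
uniformly in the points.

Call a disk $B\Subset\Omega$ \emph{good} if $F_\e$ converges in $W^{r,p}(\partial B)$, and hence uniformly on $\partial B$, along some sequence $\e\to0$. We denote the limit by $F|_{\partial B}$. By the Fubini property of fractional Sobolev spaces \cite[2.3.4]{RS} and the one-dimensional Sobolev embedding, for every $x$ and small $R$ there is a good disk $B$ centered at $x$, with radius in $(R,2R)$, such that
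\begin{equation}\label{circle}
(\osc_{\partial B}F)^p\lesssim E(x,R).
\end{equation}
If a good circle is cut into $N$ equal arcs $J$, the same embedding and H\"older's inequality give $\sum_J(\osc_JF)^2\lesssim N^{1-2r}\to0$. So every Lipschitz image of $F(\partial B)$ in $\R^2$ is a null set.

\section{A Proof of Theorem \ref{rigid}}\label{secrigid}

\begin{lemma}\label{degree}
Let $B$ be a good disk. Let $\Phi$ (with values in $\R^2$) and $\Psi$ be smooth near a compact set that contains $F_\e(\overline B)$ for all small $\e$, and put $f_\e=\Phi(F_\e)$, $f=\Phi(F)$. Let $X_\e:\overline B\to\R^2$ be smooth, uniformly Lipschitz and uniformly convergent to $X$. Assume that for $|\tau|\le1$
\[
\det\nabla(f_\e+\tau X_\e^\perp)=\Psi(F_\e)\det\two_\e+\tau^2b_\e+O(|\nabla g_\e||\nabla F_\e|),\qquad b_\e\ge b>0 .
\]
Then $f(x)\in f(\partial B)$ for a.e.\ $x\in B$.
\end{lemma}

\begin{proof}
Let $\zeta\ge0$ be smooth with integral one, supported in a closed disk that misses $f(\partial B)$. Put $f^\tau_\e=f_\e+\tau X_\e^\perp$. For small $\tau$, and small $\e$ in the sequence belonging to $B$, the function $\zeta(f_\e^\tau)$ has compact support in $B$. The degree $d$ of $f^\tau_\e$ over that disk does not depend on $\tau$ or $\e$. By Lemma \ref{moll} and \eqref{gauss} with $\psi=\zeta(f^\tau_\e)\Psi(F_\e)$,
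\[
d=\int_B\zeta(f^\tau_\e)\det\nabla f^\tau_\e=\tau^2\int_B\zeta(f_\e^\tau)\,b_\e+o(1).
\]
The choice $\tau=0$ shows that $d=0$. Hence $\int_B\zeta(f+\tau X^\perp)=0$ for small $\tau\ne0$, and letting $\tau\to0$ gives $\int_B\zeta(f)=0$.
\end{proof}

\emph{Continuity.} By \eqref{darboux}, the lemma applies to $f_\e=\nabla u^m_\e$ and $X_\e(x)=x$. With \eqref{circle} we get
\begin{equation}\label{osc}
(\operatorname{ess\,osc}_{B(x,R)}F)^p\lesssim E(x,R).
\end{equation}
By \eqref{sumE}, $F$ has a continuous representative, so $u\in C^1$.

\emph{Developability.} Near a given point we may assume that the normal is close to the vertical. Then $X=(u^1,u^2)$ is an orientation preserving $C^1$ diffeomorphism and $u^3=\phi\circ X$. Likewise $u_\e^3=\phi_\e\circ X_\e$, and $f_\e=\nabla\phi_\e\circ X_\e=-(n^1_\e,n^2_\e)/n^3_\e$ is a smooth function of $F_\e$. We have
\[
\det\nabla(f_\e+\tau X_\e^\perp)=\big(\det\nabla^2\phi_\e\circ X_\e+\tau^2\big)\det\nabla X_\e
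=\frac{\det\two_\e}{(n_\e^3)^3\sqrt{\det g_\e}}+\tau^2\det\nabla X_\e .
\]
By Lemma \ref{degree} and continuity, $f(B)\subset f(\partial B)$ for good disks. So the range of $\nabla\phi$ is a null set.

We use Korobkov's theorem \cite{Ko}: if the gradient of a $C^1$ function of two variables has a range with empty interior, then each point is the center of a disk in which every point lies on a chord along which the gradient is constant. Such a chord for $\phi$ lifts to a straight segment on the surface. Its preimage under $u$ is a curve of the same length, and this curve is straight because $u$ is locally $1$-Lipschitz. Along it, the tangential derivative of $u$ and the normal are constant, and hence so is $F$. Thus $F$ has the same local chord property. For continuous maps this property implies the global alternative in the definition of developability \cite[Proposition 2.1]{DLP}.

\emph{H\"older regularity.} Take a disk with the chord property for $F$, and points $x,y$ in the concentric disk of half the radius, with $|x-y|=R$ small and $F(x)\ne F(y)$. The chords through $x$ and $y$ do not meet, so they stay within distance $CR$ of each other over a length independent of $R$. We can therefore find at least $c/R$ disks of radius $CR$, with centers $CR$ apart, each of which meets both chords. By \eqref{osc} and \eqref{sumE}, $|F(x)-F(y)|^p=o(R)$. Since $1/p=s/2$, the proof is complete. \qed

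\section{Cells and ridges}\label{seccells}

From now on $3<p\le4$ and $\gamma=(p-3)/2$. The letter $\delta$ denotes a small parameter, and
\[
\theta=\delta^{2-\gamma},\qquad\text{so that}\quad\delta^2\ll\theta\le\delta .
\]
We also use a small absolute constant $\sigma>0$, which is fixed in Section \ref{secstage}.

\subsection{The cost of a short map}
For $u$ with values in $\R^3$, and for $U=(v,w)$ with values in $\R\times\R^2$, define the defects
\[
D(u)=I-(\nabla u)^T\nabla u,\qquad \D(U)=-\nabla v\otimes\nabla v-2\sym\nabla w .
\]
The equation $\D(U)=0$ is the von K\'arm\'an system. It governs small slopes, since
\begin{equation}\label{vK}
u=(x+\kappa^2w,\kappa v)\quad\Longrightarrow\quad D(u)=\kappa^2\big(\D(U)-\kappa^2(\nabla w)^T\nabla w\big).
\end{equation}
The defect $\D$ is unchanged by the \emph{rigid motions}
\[
(v,w)\mapsto\big(v+b\cdot x+c,\ w-vb-\tfrac12(b\cdot x)b+\omega x^\perp+c'\big).
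\]
Solutions are also preserved by the dilations $RU(x/R)$, the scalings $(av,a^2w)$, and the linear changes $(v\circ L,L^Tw\circ L)$. We put $\Xi(x)=(0,-x/2)$, so that $\D(U+\theta\Xi)=\D(U)+\theta I$.

\begin{definition}
A \emph{cell} for a smooth map $u$ is a disk $B$ of radius $h$ together with an \emph{amplitude} $\rho>0$, such that $u$ is defined on $\overline{2B}$ and satisfies there
\[
|D(u)-\rho^2I|<\sigma\rho^2,\qquad h|\nabla^2u|<\rho .
\]
Cells for $U=(v,w)$ are defined in the same way, using $\D(U)$ and $\nabla^2v$. The \emph{cost} of a compact set is the infimum of $\sum\rho_i^p$ over its finite coverings by cells.
\end{definition}

The cost is subadditive and invariant under dilations and rigid motions. The scaling $(av,a^2w)$ multiplies it by $|a|^p$. A covering by cells persists under $C^2$-small perturbations.

\begin{lemma}\label{count}
Suppose that on the $\delta$-neighborhood of a compact set of bounded diameter we have $|\D(U)-\vartheta I|\le\frac34\sigma\vartheta$, where $\vartheta$ is a function comparable to $\theta$ with $|\nabla\vartheta|\lesssim\theta$. Suppose also that $|\nabla^2v|\lesssim1/\delta$ on a bounded number of strips of width $O(\delta)$, and $|\nabla^2v|\lesssim1$ elsewhere. Then for small $\delta$ the set has cost $O(\delta^\gamma)$.
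\end{lemma}

\begin{proof}
Use cells of amplitude $\sqrt\vartheta$, with radius $c\delta\sqrt\theta$ near the strips and $c\delta$ elsewhere. Their number is $O(\theta^{-1}\delta^{-1}+\delta^{-2})=O(\theta^{-1}\delta^{-1})$. Finally,
$\theta^{p/2-1}\delta^{-1}=\delta^{p-3-\gamma(p/2-1)}\le\delta^\gamma$.
\end{proof}

\subsection{Rounding a crease}
Let $\varphi\in C_c^\infty(-1,1)$ now be an even mollifier on the line, and fix an even $Z\in C_c^\infty(\{2<|y|<3\})$ with $\int Z'^2=1$. Put $G=|\cdot|*\varphi+a_0Z$, with $a_0>0$ chosen so that $\int(G'^2-1)=0$, and put $H(y)=\frac12\int_0^y(1-G'^2)$. For $|y|\ge3$ we have $G=|y|$ and $H=0$.

Let $(y,z)$ be orthonormal coordinates. A continuous map that is affine on both sides of $\{y=0\}$ has the form $P=\bar P+|y|(a,b)$ with $\bar P$ affine. Its \emph{rounding of width $\delta$} is
\begin{equation}\label{round}
P^\delta=\bar P+\delta G(y/\delta)\,(a,b)+a^2\delta H(y/\delta)\,(0,e_y).
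\end{equation}
It equals $P$ for $|y|\ge3\delta$, and rounding commutes with rigid motions. If $\D^\pm$ are the defects of $P$ on the two sides, then $G'^2+2H'=1$ gives
\begin{equation}\label{rounddef}
\D(P^\delta)=\tfrac12(\D^++\D^-)+\tfrac12G'(y/\delta)(\D^+-\D^-).
\end{equation}
In particular, the rounding of a solution is a solution.

A \emph{cylinder} is a solution of the form $(V(y),W(y)e_y)$, which means that $2W'=-V'^2$. A piecewise affine solution with parallel creases becomes a cylinder after a rigid motion. Indeed, its $z$-derivative is constant and can be made zero, and then the equation forces $w\cdot e_z$ to be constant. The next lemma changes the profile of a cylinder.

\begin{lemma}\label{ridge}
Let $\delta\le1/4$. Let $U_0,U_1$ be smooth cylinders that coincide for $|y|\ge\delta$, with $|V_i'|+\delta|V_i''|\le A$ and with $V_0$ affine on $[\delta,2\delta]$. There is a smooth $U=(v,w)$, equal to $U_0$ for $z\le1$ and to $U_1$ for $z\ge2$, such that
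\[
|\D(U)|\lesssim A^2\delta^2,\qquad|\nabla v|+\delta|\nabla^2v|\lesssim A .
\]
For $|y|\ge2\delta$ we have $v=V_0$, and $U-U_0$ is $O(A^2\delta^2)$ in $C^1$. It vanishes for $|y|\ge1$.
\end{lemma}

\begin{proof}
Choose $Y\in C_c^\infty(\delta,2\delta)$ with $\int Y'^2=\int(V_1'-V_0')^2$ and $|Y'|+\delta|Y''|\lesssim A$. Let $\phi(z)$ increase smoothly from $0$ for $z\le1$ to $\pi/2$ for $z\ge2$, and set
\[
v=V_0\cos^2\phi+V_1\sin^2\phi+Y\sin\phi\cos\phi .
\]
Since $W_0=W_1$ on both sides, $\int(V_1'^2-V_0'^2)=0$. By the choice of $Y$, it follows that $\int(v_y^2-V_0'^2)\,dy=0$ for every $z$. Let $w=We_y+Se_z$, where
\[
W=W_0-\frac12\int_{-\infty}^y(v_y^2-V_0'^2),\qquad S=-\chi(y)\int_{-\infty}^y(W_z+v_yv_z),
\]
and $\chi\in C^\infty_c(-1,1)$ equals $1$ for $|y|\le1/2$. The $z$-derivatives of $v$ and $W$ vanish for $|y|\ge2\delta$, and are $O(A\delta)$ and $O(A^2\delta)$ respectively. So the integral in $S$ and its $z$-derivative are $O(A^2\delta^2)$. Now $\D_{yy}=0$, $\D_{yz}$ is $\chi'$ times that integral, and $\D_{zz}=-v_z^2-2S_z$.
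\end{proof}

Outside the strip the lemma changes only $w$, and $\D$ is affine in $w$. We may therefore apply it to several disjoint strips at once and add the changes.

\section{The cost of a vertex}\label{seccones}

\subsection{Patterns and cones}
A \emph{pattern} is a continuous solution of $\D(P)=0$ on $\R^2$ that is affine on each of finitely many polygonal pieces. A \emph{cone} is a positively $1$-homogeneous pattern. A pattern determines a cone at each of its finitely many vertices, and a cone at infinity $\Gamma=\lim_{R\to\infty}P(R\,\cdot)/R$. The difference $P-\Gamma$ is bounded.

Let $U$ be $1$-homogeneous, and write $v=rg(\phi)$ and $w=r(ae_r+be_\phi)$ in polar coordinates. Then
\[
\D_{rr}=-g^2-2a,\qquad\D_{r\phi}=-gg'-a',\qquad\D_{\phi\phi}=-g'^2-2a-2b',
\]
and so
\begin{equation}\label{Q}
Q(v):=\int_0^{2\pi}(g^2-g'^2)=\int_0^{2\pi}(\D_{\phi\phi}-\D_{rr}).
\end{equation}
A piecewise linear homogeneous $v$ therefore belongs to a cone if and only if $Q(v)=0$. In that case $w$ is determined up to $\omega x^\perp$, and we often describe the cone by $v$ alone.

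Suppose that the creases lie on the rays through unit vectors $e_i$, with consecutive angles less than $\pi$. Let $g_i=v(e_i)$, and let $J_i$ be the jump of $g'$ at $e_i$. Then $g''+g=\sum J_i\delta_{e_i}$, so
\begin{equation}\label{dQ}
Q=\sum_ig_iJ_i,\qquad \partial Q/\partial g_i=2J_i .
\end{equation}

Let $\K(\alpha,A)$ be the set of cones whose creases make angles at least $\alpha$ with each other and have $|J_i|\le A$. Rounding all creases of a cone $\Gamma$ with a small width $\delta$ gives a smooth solution $\Gamma^\delta$ on $\{|x|\ge1/4\}$.

\begin{definition}
A \emph{$\delta$-filling} of $\Gamma$ is a smooth map on $B_2$ that equals $\Gamma^\delta+\theta\Xi$ outside $B_{1/2}$. We let $\E_\delta(\Gamma)$ be the infimum, over all $\delta$-fillings, of the cost of $\overline{B_1}$.
\end{definition}

\begin{lemma}\label{basic}
The limit $\E(\Gamma)=\lim_{\delta\to0}\E_\delta(\Gamma)$ exists. On $\K(\alpha,A)$ the following hold.
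\begin{itemize}
\item[(i)] $|\E_\delta-\E|\le C\delta^\gamma$ for $\delta\le\delta_0$, where $C$ and $\delta_0$ depend on $\alpha,A,p$.
\item[(ii)] $\E\le C(\alpha,p)A^p$.
\item[(iii)] $\E$ is upper semicontinuous.
\end{itemize}
Moreover, $\E(\Gamma)=0$ if $\Gamma$ is linear or has a single straight crease.
\end{lemma}

\begin{proof}
Let $\delta(r)\le\delta_0$ be a function whose values on each dyadic interval are comparable. Apply Lemma \ref{ridge}, rescaled, to each crease in successive annuli of ratio $4$. This gives a map $U$ whose ridges have width comparable to $\delta(|x|)|x|$, with $|\D(U)|\lesssim\delta(|x|)^2$. Now add $\vartheta(|x|)\Xi$, where $\vartheta(r)$ is comparable to $\delta(r)^{2-\gamma}$ and $|r\vartheta'|\le\sigma\vartheta/4$. This adds $\vartheta I+r\vartheta'e_r\otimes e_r$ to the defect. If $\delta_0$ is small, Lemma \ref{count} shows that the annulus at radius $r$ costs $O(\delta(r)^\gamma)$.

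Given $\delta,\delta'\le\delta_0$, let $\delta(r)$ pass from $\delta$ to $\delta'$ like a small power of $r$, as $r$ decreases from $1/2$. Then insert a dilated $\delta'$-filling. Summing a geometric series gives
\[
\E_\delta\le\E_{\delta'}+C\max(\delta,\delta')^\gamma .
\]
To bound $\E_{\delta_0}$, normalize $\Gamma$ by a rigid motion so that $|\nabla\Gamma|\le C$. Keep $\delta(r)=\delta_0$, and raise $\vartheta$ to a large constant over a bounded number of annuli. In the next annulus cut $U$ off to zero, keeping the term $\vartheta\Xi$. The error in the defect is bounded, so it is less than $\sigma\vartheta/2$ if the constant is large. Thus $\E_{\delta_0}\le C(\alpha,A,p)$. This proves (i) and the existence of the limit.

The scaling $(av,a^2w)$ of a filling has $a^2\theta$ in place of $\theta$. We can return to $\theta$ over a number of annuli that does not depend on $\delta$, at cost $O(\delta^\gamma)$. Hence scaling a cone multiplies $\E$ by $|a|^p$, and (ii) follows from the case $A=1$.

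Let $\Gamma_j\to\Gamma$, in the sense that the rays and the gradients on the sectors converge, and fix $\delta$. Then $\Gamma_j^\delta\to\Gamma^\delta$ in $C^2$ on $\{1/4\le|x|\le2\}$. Take a smooth $\chi$ that is $0$ on $B_{1/4}$ and $1$ outside $B_{1/2}$. Adding $\chi(\Gamma_j^\delta-\Gamma^\delta)$ to a filling of $\Gamma$ gives a filling of $\Gamma_j$, and a given covering by cells persists for large $j$. So $\E_\delta$ is upper semicontinuous, and (iii) follows from (i).

In the last case $\Gamma^\delta+\theta\Xi$ is itself a filling, and Lemma \ref{count} applies.
\end{proof}

The next lemma lets us ignore the lengths and spacings of the creases in a pattern.

\begin{lemma}\label{subst}
If a pattern $P$ has the cones $\Gamma_1,\dots,\Gamma_N$ at its vertices and the cone $\Gamma$ at infinity, then $\E(\Gamma)\le\sum_i\E(\Gamma_i)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $P$. After a dilation, $P$ is conical in disjoint disks of radius $2$ about its vertices. Round all creases with width $\delta$, and insert $\delta$-fillings of the $\Gamma_i$ in these disks. Outside the disks we add $\theta\Xi$ at the end of the construction.

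Group the unbounded creases by direction. Far out in one such direction, $P$ is a cylinder after a rigid motion. Its profile $V$ is piecewise affine, and we may assume that $V'=\pm a$ for $\pm y\ge L$. The corresponding profile of $\Gamma$ is $a|y|$, where $a=0$ is allowed.

We define a smooth profile $V_\lambda$ for each scale $\lambda>0$. Let $\lambda_0$ be small compared with the spacing of the creases. For $\lambda\le\lambda_0$, round each crease with width $\lambda$. For $\lambda\ge L$, put
\[
V_\lambda=V*\varphi_\lambda+a_\lambda\lambda Z(\cdot/\lambda),\qquad
\lambda a_\lambda^2=\int\big(V'^2-(V*\varphi_\lambda)'^2\big),
\]
where $a_\lambda a\ge0$. The integral is nonnegative by Jensen's inequality, since $\int(V'^2*\varphi_\lambda-V'^2)=0$. For $\lambda_0<\lambda<L$, put $V_\lambda=V_L$.

In all cases $\int(V_\lambda'^2-V'^2)=0$. So $V_\lambda$ is the profile of a cylinder that agrees with $P$ outside a bounded number of strips of width $O(\lambda)$, and $|V_\lambda'|+\lambda|V_\lambda''|\lesssim1$. As $\lambda\to\infty$, we have $a_\lambda^2=a^2a_0^2+O(1/\lambda)$, and hence
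\begin{equation}\label{profile}
\lambda^{-1}V_\lambda(\lambda y)=aG(y)+O(\lambda^{-1/2})\quad\text{in }C^2 .
\end{equation}

Lemma \ref{ridge} joins any two of these profiles whose scales are comparable. Apply it in successive annuli, keeping the scale comparable to $\delta|x|$, until the scale is $\delta R$ for $|x|\ge R/8$, where $R=\delta^{-9}$. The resulting map $U$ has defect $O(\delta^2)$ outside the vertex disks. By \eqref{profile} and the boundedness of $P-\Gamma$, the map $U(Rx)/R$ differs from $\Gamma^\delta$ by $O(\delta^3)$ in $C^2$ on $\{1/4\le|x|\le2\}$. Cut off this difference in $\{1/4\le|x|\le1/2\}$ and add the term $\theta\Xi$. We obtain a $\delta$-filling of $\Gamma$.

Lemma \ref{count} applies to the bounded part of $P$ outside the unit disks about the vertices, and to each of the $O(|\log\delta|)$ annuli. Therefore
$\E_\delta(\Gamma)\le\sum_i\E_\delta(\Gamma_i)+C\delta^\gamma|\log\delta|$.
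\end{proof}

\subsection{Subdividing a vertex}
A \emph{fold} is a cone with $v=\pm|\min(\xi_1,\xi_2)|$, where $\xi_1,\xi_2$ are independent linear forms. Up to sign, the folds are the images of $\big|x_2-|x_1|\big|$ under linear changes of variables.

Let $\Gamma$ be a cone, and let $S$ be a sector of angle less than $\pi$, spanned by $e_-$ and $e_+$. Let $e$ be a vector in the interior of $S$, and assume that $v$ is linear between $e_-$ and $e$ and between $e$ and $e_+$. After a rigid motion $v(e_\pm)=0$. Then $v=am$ on $S$, where $m=\min(\xi_1,\xi_2)$ and the linear forms $\xi_1,\xi_2$ vanish at $e_-,e_+$ respectively and equal $1$ at $e$.

The \emph{flip} of $\Gamma$ at $e$ is the cone $\Gamma'$ obtained by replacing $v$ with $-v$ on $S$ and keeping $w$. We call $|a|$ its \emph{height}. In the original frame, the flip reflects $v(e)$ about the linear interpolant of $v(e_\pm)$.

If we instead replace $v$ on $S$ with $a(|m-1|-1)$, then $\nabla v\otimes\nabla v$ is again unchanged. We get a pattern with $\Gamma$ at infinity, $\Gamma'$ at the origin, and the fold $a|m|$ at the point $e$. By Lemma \ref{subst},
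\begin{equation}\label{flip}
\E(\Gamma)\le\E(\Gamma')+\E(a|m|).
\end{equation}

\begin{lemma}\label{fold}
Every fold has $\E=0$.
\end{lemma}

\begin{proof}
Let $k$ be a large even integer and $\e=k^{-2}$.

\emph{Step 1: $k^2$ thin folds.} Let $\beta$ be a convex piecewise affine function whose slope increases from $-1$ to $1$ in $k^2$ equal steps. The function $x_2-\beta(x_1)$ belongs to a pattern, and hence so does $|x_2-\beta(x_1)|$, with the same $w$. The latter pattern has the cone $\big|x_2-|x_1|\big|$ at infinity. It has $k^2$ vertices, whose cones are the images of
\[
T=\big|x_2-\e|x_1|\big|
\]
under shears $x_2\mapsto x_2-bx_1$ with $|b|\le1$.

\emph{Step 2: $k$ small flips for each thin fold.} Put $\phi=\pi/k$, and define $\mu$ by $\cos^2\phi=(\mu-\e)/(\mu+\e)$. Then $\mu\to2/\pi^2$ as $k\to\infty$. Consider the vectors
\[
e_0=(1,\e),\qquad e_1=(1,\mu),\qquad e_2=(0,1),\qquad e_3=(-1,\e).
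\]
Starting from $T$, we flip alternately at $e_2$, between $e_1$ and $e_3$, and at $e_1$, between $e_0$ and $e_2$. The values $v(e_0)=v(e_3)=0$ never change. Write $v(e_1)=\sqrt{\mu^2-\e^2}\,\zeta_1$ and $v(e_2)=\zeta_2$. Since $e_2=(e_1+e_3)/(\mu+\e)$ and $e_1=e_0+(\mu-\e)e_2$, the two flips are
\[
\zeta_2\mapsto2\zeta_1\cos\phi-\zeta_2,\qquad\zeta_1\mapsto2\zeta_2\cos\phi-\zeta_1 .
\]
Initially $(\zeta_2,\zeta_1)=(1,\cos\phi)$. So the $j$-th flip replaces $\cos(j-1)\phi$ with $\cos(j+1)\phi$, and its height is $O(1/k)$. After $k$ flips, $(\zeta_2,\zeta_1)=(-1,-\cos\phi)$. The cone has then become $\e|x_1|-x_2$, which has a single straight crease.

The angles between the creases of the $k$ folds produced by these flips are bounded below, uniformly in $k$. By \eqref{flip} and Lemma \ref{basic}(ii), $\E(T)\lesssim k\cdot k^{-p}$. Flips commute with linear changes of variables. So the same bound holds for $T\circ L$, uniformly for $L$ in a compact set of invertible matrices.

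Now apply any fixed linear change to the pattern of Step 1. By Lemma \ref{subst}, the corresponding fold has $\E\lesssim k^2\cdot k^{1-p}=k^{3-p}$. Let $k\to\infty$.
\end{proof}

To pass to general cones, we flip until the cone is convex, as in the Erd\H{o}s--Nagy theorem on polygons \cite{Nagy}.

\begin{proposition}\label{zero}
Every cone has $\E=0$.
\end{proposition}

\begin{proof}
Add rays with zero jump until consecutive rays make angles less than $\pi/2$. We work with the piecewise linear functions on these rays, modulo linear functions. A flip at each ray $e_i$ is then defined. By \eqref{flip} and Lemma \ref{fold}, a flip does not decrease $\E$. By Lemma \ref{basic}(iii), $\E(\Gamma)\le\E(\Gamma_*)$ for every $\Gamma_*$ in the closure $\mathcal O$ of the orbit of $\Gamma$ under flips. The set $\mathcal O$ is invariant under flips.

Let $\bar g$ be the mean of $g$, and let $g^{(j)}$ be its $j$-th Fourier mode. Then
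\[
Q(v)=2\pi\bar g^2-\sum_{j\ge2}(j^2-1)\|g^{(j)}\|_{L^2}^2 .
\]
So $\bar g\neq0$ where $Q>0$, and on $\{Q=0\}$ the number $|\bar g|$ controls $v$ modulo linear functions. Hence $|\bar g|$ attains its minimum on $\mathcal O$ at some $\Gamma_*$. Changing the sign of $v$ throughout if necessary, we may assume that $\bar g\ge0$ at $\Gamma_*$.

Suppose that $J_i<0$ for some $i$. Then $\Gamma_*$ is not linear, so $\bar g>0$, and the flip at $e_i$ lowers $g_i$. The function $Q$ is strictly concave in $g_i$ and vanishes before and after the flip. So it is positive in between, and $\bar g$ cannot vanish there. Thus the flip strictly lowers $\bar g$ and leaves it nonnegative, which contradicts minimality.

Therefore all $J_i\ge0$, and $v$ is the support function of a convex polygon of area $Q(v)/2=0$. This polygon is a segment or a point. So $\Gamma_*$ has at most one straight crease, and $\E(\Gamma_*)=0$.
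\end{proof}

\begin{corollary}\label{uniform}
Given $\alpha$ and $A$, there is $C$ such that for each small $\delta$ the following holds, with some $M=M(\delta,\alpha,A,p)$. Every $\Gamma\in\K(\alpha,A)$ with $|\nabla\Gamma|\le A$ has a $\delta$-filling of $C^2$ norm at most $M$, for which $\overline{B_1}$ is covered by cells with $\sum\rho_i^p\le C\delta^\gamma$. Moreover, the inequalities defining these cells hold with margin $1/M$.
\end{corollary}

\begin{proof}
By Proposition \ref{zero} and Lemma \ref{basic}(i), $\E_\delta(\Gamma)\le C\delta^\gamma$. The set of cones in question is compact. As in the proof of Lemma \ref{basic}(iii), a filling of one cone yields fillings of all nearby cones, with the same cells. Take a finite subcover.
\end{proof}

\section{One stage of the iteration}\label{secstage}

\subsection{An acute triangulation}
We need acute triangles of varying size. The following lemma is in the spirit of \cite{BEG}.

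\begin{lemma}\label{mesh}
Let $\ell:\R^2\to(0,\infty)$ be bounded above and below, with Lipschitz constant at most a small absolute constant. There is a triangulation of $\R^2$ by acute triangles, each of diameter comparable to the values of $\ell$ on it. Up to similarity, the triangles belong to a finite list that does not depend on $\ell$.
\end{lemma}

\begin{proof}
Start from an equilateral lattice with side a power of $2$ larger than $\sup\ell$. Divide a triangle of side $2^{-j}$ into four if $\ell\le2^{-j}$ at all three of its vertices, and repeat. The process stops. Near a final triangle of side $2^{-j}$ we have $0.9\le2^j\ell\le2.1$. So at most two consecutive sizes occur near any triangle.

A final triangle has at most one side in common with a divided triangle of the same size. Otherwise all its vertices would satisfy the condition, and it would have been divided. If there is such a side, join its midpoint to the opposite vertex. Then move the midpoint by $2^{-j}/100$ directly away from that vertex.

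Since only two sizes occur locally, the vertices of the bisected triangle are not moved, so both of its halves are acute. For the same reason, the smaller triangles at the moved point are not bisected, and they remain nearly equilateral.
\end{proof}

\subsection{Halving the cost}

\begin{proposition}\label{stage}
Let $3<p\le4$. There are $\rho_*\in(0,1)$ and $M$ with the following property. Let a compact set $K$ be covered by finitely many cells for $u$, with amplitudes $\rho_i\le\rho_*$ and radii $h_i\le h_*$. Then there is a smooth map $u'$, and a finite covering of $K$ by cells for $u'$ with radii at most $h_*$ and amplitudes $\rho'_j\le\frac12\max\rho_i$, such that for all $q\in[p,4]$
\begin{gather*}
\sum_j(\rho_j')^q\le\frac12\sum_i\rho_i^q,\qquad[\nabla u'-\nabla u]^q_{W^{2/q,q}(K)}\le M\sum_i\rho_i^q,\\
h_*^{-1}\|u'-u\|_{C^0(K)}+\|\nabla u'-\nabla u\|_{C^0(K)}\le M\max\rho_i .
\end{gather*}
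\end{proposition}

\begin{proof}
We choose, in this order, small absolute constants $\sigma$ and $t$, then $\delta$, and finally $\rho_*$. Implicit constants do not depend on $t$, $\delta$ or $\rho_*$, and in Steps 1 and 2 they are absolute.

\emph{Step 1: the mesh.} Let $x_i$ be the centers of the cells. The function
\[
h(x)=\max\big\{\min_ih_i,\ \max_i(2h_i-|x-x_i|)\big\}
\]
is $1$-Lipschitz, and $h\ge h_i$ on the $i$-th cell. For $x\in K$, the disk $B(x,h(x))$ lies in a doubled cell. On $\bigcup_{x\in K}B(x,h(x)/8)$, define $\rho(x)^2$ as the mean of $\frac12\operatorname{tr}D(u)$ over $B(x,h(x)/2)$. On this set,
\[
|D(u)-\rho^2I|\lesssim\sigma\rho^2,\qquad|\nabla^2u|+|\nabla\rho|\lesssim\rho/h .
\]

Apply Lemma \ref{mesh} with $\ell=th$. Keep the triangles $T$ whose distance from $K$ is at most a fixed large multiple of their diameter, and let $\rho_T$ be a value of $\rho$ on $T$. The values of $h$ on the $i$-th cell are comparable to each other and at least $h_i$. So $O(t^{-2})$ triangles are kept on account of that cell, and they have $\rho_T\lesssim\rho_i$. Hence
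\begin{equation}\label{sumT}
\sum_T\rho_T^q\lesssim t^{-2}\sum_i\rho_i^q .
\end{equation}

Near a point $x_0$ we use \emph{normalized coordinates}. We put $\kappa=\rho(x_0)$, take $\ell_0$ comparable to $\ell(x_0)$, and write, after a rigid motion of $\R^3$,
\[
u(x_0+\ell_0x)=\ell_0\big(x+\kappa^2w(x),\kappa v(x)\big)
\]
on a disk of fixed large radius. Choose the rigid motion so that the normal at $x_0$ is $(0,0,1)$ and the skew part of $\nabla w$ has mean zero. Then $|\nabla v|\lesssim t$ and $\kappa|\nabla w|\lesssim t+\kappa$. By \eqref{vK}, $2\sym\nabla w=-I+O(\sigma+t+\kappa)$. Korn's inequality in $L^4$ and Morrey's inequality give, after a translation,
\begin{equation}\label{near}
\|(v,w)-\Xi\|_{C^0}\lesssim\sigma+t+\kappa .
\end{equation}

\emph{Step 2: a piecewise affine map.} Let $O_T$ be the circumcenter of $T$. If $T$ and $T'$ share the side $AB$, we choose a point $N$ on the segment $O_TO_{T'}$, and divide the quadrilateral $AO_TBO_{T'}$ into four triangles with vertex $N$. This gives a new triangulation. We look for a map $\tilde u$ that is affine on its triangles, equals $u$ at the old vertices, and satisfies
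\begin{equation}\label{edges}
|\tilde u(a)-\tilde u(b)|^2=(1-\theta\rho_{ab}^2)|a-b|^2
\end{equation}
on every new edge $ab$. Here $\rho_{ab}$ is the value of $\rho$ at the midpoint of $AB$ for the four edges at $N$, and at $O_T$ for the edges from $O_T$ to the vertices of $T$.

In normalized coordinates write $\tilde u$ as $\tilde U=\Xi+(v,\xi)$. Then \eqref{edges} becomes
\[
|a-b|^2-(v(a)-v(b))^2-2(\xi(a)-\xi(b))\cdot(a-b)=O(\theta+\kappa^2),
\]
where the right hand side is equally small in $C^1$ as a function of the unknowns. We first solve the model problem, in which the right hand side is zero and $(v,\xi)=0$ at the old vertices.

At $O_T$ take $\xi=0$, and let $v$ be the circumradius $r$. The Jacobian of the three equations has the rows $-2(r,O_T-a)$, where $a$ runs over the vertices of $T$. It is invertible.

For $N$, choose coordinates with $A,B=(\mp l,0)$, $O_T=(0,d)$ and $O_{T'}=(0,-d')$. Here $d,d'>0$ by acuteness, and the circumradii are $r=\sqrt{l^2+d^2}$ and $r'=\sqrt{l^2+d'^2}$. The unknowns are $N=(0,y)$, $z=v(N)$ and $(\xi_1,\xi_2)=\xi(N)$. With $\zeta=\xi_2-y$, the four equations are equivalent, by linear combinations, to
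\[
\xi_1=0,\qquad rz+d\zeta=l^2,\qquad r'z-d'\zeta=l^2,\qquad y^2+2\zeta y+z^2-l^2=0 .
\]
The two middle equations determine $\zeta$ and $z=l^2(d+d')/(rd'+r'd)\in(0,l)$. The last polynomial is negative at $y=0$ and equals $(r-z)^2>0$ at $y=d$. So it has a simple root in $(0,d)$, which we choose. This solution is nondegenerate as well.

There are finitely many model problems up to similarity. By \eqref{near} and the implicit function theorem, \eqref{edges} has a locally unique solution close to the model one, provided $\sigma$, $t$, $\theta$ and $\rho_*$ are small. This fixes $\sigma$. The equations involve only distances in $\R^3$, so by local uniqueness the solution does not depend on which nearby $x_0$ is used to normalize.

The new triangles are uniformly nondegenerate, $\tilde U$ is uniformly Lipschitz, and by \eqref{edges}
\begin{equation}\label{PLdef}
D(\tilde u)=\theta\rho^2(I+O(t)).
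\end{equation}
The model $v$ has a strict minimum at each old vertex and a strict maximum at each $O_T$. Along $O_TO_{T'}$ it has a strict minimum at $N$. So at every vertex of the new triangulation, $\nabla v$ has a jump of size at least an absolute constant across some edge.

\emph{Step 3: the edges.} Choose an absolute $c>0$ so that the disks $B(a,10c\ell(a))$ about the vertices $a$ are disjoint, and each meets only the edges at its own center. Near an edge, write $\tilde u=\bar u+|y|\mathbf b$ with $\bar u$ affine and $|\mathbf b|\lesssim\rho$. Let $\lambda$ be the value of $c\delta\ell$ at the midpoint of the edge, and replace $\tilde u$ with
\[
\bar u+\lambda G(y/\lambda)\mathbf b+|\mathbf b|^2\lambda H(y/\lambda)\,\partial_y\bar u .
\]
Outside the disks $B(a,c\ell(a))$ these changes have disjoint supports. They define a smooth map $\hat u$ there.

Identity \eqref{rounddef} holds for $D(\hat u)$ up to an error $O(\rho^4)$. So $\hat u$ satisfies \eqref{PLdef} if $\rho_*^2\le t\theta$. For small $t$, the covering in the proof of Lemma \ref{count} shows that the part of $T$ outside the disks $B(a,9c\ell(a))$ costs $O(\delta^\gamma\rho_T^p)$.

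\emph{Step 4: the vertices.} Normalize at a vertex $a$, with $\ell_0=c\ell(a)$. Up to a constant, $\tilde U$ is $1$-homogeneous on $B_{10}$. By \eqref{vK} and \eqref{PLdef}, $\D(\tilde U-\theta\Xi)=O(t\theta)$. So $Q(v)=O(t\theta)$ by \eqref{Q}.

Some $|J_i|$ is bounded below. By \eqref{dQ}, we can make $Q$ vanish by changing $g_i$ by $O(t\theta)$. This gives a cone $\Gamma$ with the same rays. The $w$-component of $\tilde U-\theta\Xi-\Gamma$ is continuous and piecewise linear, with symmetric gradient $O(t\theta)$. So its skew part jumps by $O(t\theta)$ across each ray, and after a rigid motion of $\Gamma$,
\[
|\nabla(\tilde U-\theta\Xi-\Gamma)|\lesssim t\theta .
\]
The cone $\Gamma$ satisfies the hypotheses of Corollary \ref{uniform} with absolute $\alpha$ and $A$.

In normalized coordinates the rounding of Step 3 agrees with \eqref{round} up to terms with a factor $\kappa^2$, and its widths $\delta_j$ lie in $[\delta/2,2\delta]$. Let $\hat\Gamma$ be the rounding of $\Gamma$ with these widths. On $\{1\le|x|\le10\}$, the normalized $\hat u$ differs from $\hat\Gamma+\theta\Xi$ by $O(t\theta)$ in $C^1$. The second derivatives of the difference are $O(1/\delta)$ in the strips and zero elsewhere.

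We now make three changes.
\begin{itemize}
\item In $\{8\le|x|\le9\}$, we pass from the normalized $\hat u$ to $\hat\Gamma+\theta\Xi$ with a cutoff function.
\item In $\{2\le|x|\le6\}$, we change the widths from $\delta_j$ to $\delta$ by Lemma \ref{ridge}.
\item In $B_2$, we insert the filling given by Corollary \ref{uniform}.
\end{itemize}
On $\{1\le|x|\le10\}$ the defect is $\theta I+O(t\theta+\delta^2)$. So Lemma \ref{count} applies once $t$, and then $\delta$, are small. This fixes $t$.

Altogether, $\overline{B_9}$ is covered by cells of total cost $O(\delta^\gamma)$. The margins of these cells and the $C^2$ norm of the map are controlled in terms of $\delta$ and $p$. If $\rho_*$ is small enough, \eqref{vK} turns them into cells for the corresponding map into $\R^3$, with amplitudes multiplied by $\kappa$. Doing this at every vertex defines $u'$.

\emph{Step 5: conclusion.} The new cells belonging to $T$ satisfy $\sum(\rho_j')^p\le C\delta^\gamma\rho_T^p$. Hence $\sum(\rho_j')^q\le(C\delta^\gamma)^{q/p}\rho_T^q$ for $q\ge p$. By \eqref{sumT}, a small enough $\delta$ gives both claims about the amplitudes. The new radii are at most $h_*$. With $\delta$ fixed, the construction gives
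\[
\ell^{-1}|u'-u|+|\nabla u'-\nabla u|+\ell|\nabla^2u'-\nabla^2u|\le M'\rho ,
\]
with $M'=M'(p)$. This proves the uniform estimates.

Finally, use a partition of unity adapted to the mesh to write $\nabla u'-\nabla u=\sum f_T$ on $K$, where the supports have bounded overlap. By scale invariance, $[f_T]_{W^{2/q,q}(\R^2)}\lesssim M'\rho_T$. For each pair of points $x,y$, only a bounded number of the differences $f_T(x)-f_T(y)$ are nonzero. So $[\sum f_T]^q\lesssim\sum[f_T]^q$, and \eqref{sumT} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{flex} and \ref{MA}}\label{secfinal}

\begin{proof}[Proof of Theorem \ref{flex}]
Let $K=\overline\Omega$ and $p_j=3+1/j$. Let $\rho_{*,j}$ and $M_j$ be the constants of Proposition \ref{stage} for $p_j$. Choose $\rho_0\le\rho_{*,1}$ so small that $u_0$ is strictly short for the metric $(1-\rho_0^2)I$ near $K$. By the Nash--Kuiper theorem \cite{Nash,Kuiper}, there is a $C^1$ isometric immersion of this metric within $\e/3$ of $u_0$. Mollifying it gives a smooth $u_1$ within $\e/2$ of $u_0$, with $|D(u_1)-\rho_0^2I|<\sigma\rho_0^2$ near $K$. For every small $h_*$, finitely many cells of amplitude $\rho_0$ and radius $h_*$ cover $K$.

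Apply Proposition \ref{stage} finitely many times with $p_1$, then finitely many times with $p_2$, and so on. We make the $j$-th block of stages so long that at its end the amplitudes satisfy
\[
\max\rho_i\le\rho_{*,j+1},\qquad M_{j+1}\max\rho_i\le2^{-j}\rho_0,\qquad M_{j+1}\sum_i\rho_i^{p_j}\le2^{-4j}.
\]
The maps then converge in $C^1(K)$. The limit $u$ satisfies $D(u)=0$ and
\begin{equation}\label{close}
h_*^{-1}\|u-u_1\|_{C^0(K)}+\|\nabla u-\nabla u_1\|_{C^0(K)}\le(2M_1+2)\rho_0 .
\end{equation}
For small $h_*$ it is therefore within $\e$ of $u_0$.

Let $3<q\le4$. If $p_j\le q$, the $W^{2/q,q}$ seminorms of the gradient increments in block $j+1$ add up to $O(2^{-j})$. Only finitely many stages precede these blocks, so $\nabla u\in W^{2/q,q}(\Omega)$. The same follows for $q>4$, because $\nabla u$ is bounded and the kernel $|x-y|^{-4}$ of the seminorm does not depend on $q$.
\end{proof}

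\begin{proof}[Proof of Theorem \ref{MA}]
Let $B$ be a disk about the origin with $\overline\Omega\subset\frac12B$. Run the preceding iteration on $\overline B$, starting from $u_1(y)=(\lambda y,0)$ with $\lambda=\sqrt{1-\rho_0^2}$, and write $u=(X,u^3)$. If $\rho_0$ is small, \eqref{close} shows that $\Phi(y)=(y+X(y))/2$ is a bi-Lipschitz $C^1$ diffeomorphism of $B$ onto a set containing $\frac12B$.

In the variable $x=\Phi(y)$, put $v(x)=u^3(y)$ and $w(x)=X(y)-y$. This is a variant of the classical passage from two isometric surfaces to their midsurface. We have $X=x+w/2$ and $y=x-w/2$. So the identity $|dy|^2=|dX|^2+dv^2$ says exactly that $\D(v,w)=0$.

Let $f=\nabla v$. It is a smooth function of $\nabla u\circ\Phi^{-1}$, so it has the required regularity. For $s>1/2$, the identity $\Jac(\nabla v)=-\frac12\curl\curl(\nabla v\otimes\nabla v)$ extends by density from smooth $v$. Since $\curl\curl\sym\nabla w=0$, we get $\Jac(f)=0$.

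If $f$ is constant on a segment $[a,b]$, integrating $\D(v,w)=0$ along it gives
\[
(v(a)-v(b))^2=-2(w(a)-w(b))\cdot(a-b).
\]
Fix $\rho_0$ and let $h_*\to0$. By \eqref{close}, $v\to0$ and $w\to-2\frac{1-\lambda}{1+\lambda}\,x$ uniformly on $\frac12B$. So for small $h_*$ this identity forces $|a-b|<\e$.
\end{proof}

\end{document}
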